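\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoremintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\bE}{\mathbf E}
\newcommand{\ww}{\mathbf w}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
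\newcommand{\one}{\mathbf 1}
\newcommand{\sk}{\mathrm{Sk}}
\newcommand{\hc}{\mathrm{hc}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}
\title[The skein algebra of the torus over the integers]{The skein algebra of the torus over the integers and at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the skein algebra of the torus over $\Z[q^{\pm1}]$ for the quantum group of any reductive group with simply connected derived subgroup. It is the ring of Weyl group invariants in a quantum torus. No quantum integer is inverted, so the answer holds at every root of unity and in every characteristic. We also construct the Chebyshev--Frobenius map for these skein theories in every oriented 3-manifold, and we find the center and the generic representations of the torus algebra at roots of unity.
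\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A ribbon category assigns a \emph{skein module} $\sk(M)$ to each oriented 3-manifold $M$. It is spanned by ribbon graphs in $M$, colored by objects and morphisms of the category, and its relations are the ones that hold inside a ball. When $M$ is a thickened surface, placing one graph above another makes $\sk(M)$ an algebra. The algebra of the torus is especially important, since it acts on the skein module of every knot complement. Stated loosely, the following is known about it.

\begin{theoremintro}\label{thm:past}\leavevmode
\begin{enumerate}
\item The Kauffman bracket skein algebra of the torus is the ring of $\Z/2$-invariants in a quantum torus \cite{FG00}.
\item The Homflypt and Kauffman skein algebras of the torus are the enveloping algebras of explicit Lie algebras \cite{MS17,MPS19}.
\item For $GL_n$ and $SL_n$ at generic $q$, the skein algebra of the torus is the ring of $S_n$-invariants in a quantum torus \cite{GJV23} (see also \cite{Wen23}).
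\item If $G$ is a complex reductive group with simply connected derived subgroup, the invariant functions on the scheme of commuting pairs in $G$ are the Weyl invariant functions on the square of a maximal torus \cite{LNY24}. This is the case $q=1$.
\end{enumerate}
\end{theoremintro}

Part (2) describes the classical groups in the limit of infinite rank, and Morton, Pokorny and Samuelson \cite{MPS19} propose understanding the torus for other skein theories as well. For a general group, Sikora \cite{Sik08} suggested the Weyl invariants in a quantum torus as the right quantization. Gunningham, Jordan and Vazirani \cite[\S1.5]{GJV23} conjectured that this is the skein algebra when $q$ is not a root of unity.

The theorem of Frohman and Gelca is stronger than these later statements in one respect: it holds for every $q$. Much of the theory of the Kauffman bracket needs this generality, including positive bases, the Chebyshev--Frobenius map \cite{BW16}, and the representation theory at roots of unity \cite{FKL19}. In higher rank, the skein theory defined over $R=\Z[q^{\pm1}]$ is that of the \emph{tilting modules} of the quantum group. For $SL_2$ it is the Kauffman bracket, and for $SL_n$ it is given by webs \cite{CKM14,Eli15}. This category is not semisimple at roots of unity, and we know of no earlier description of its torus algebra there, even for $SL_n$ with general $n$.

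Let $G$ be a connected reductive group with simply connected derived subgroup, with weight lattice $\Lambda$ and Weyl group $W$. The \emph{quantum torus} $\TT$ has an $R$-basis $e_{\nu,\mu}$ indexed by $\Lambda^2$, with product
\begin{equation}\label{eq:torus}
e_{\nu,\mu}\,e_{\nu',\mu'}=q^{(\nu,\mu')-(\mu,\nu')}e_{\nu+\nu',\mu+\mu'}.
\end{equation}
The groups $W$ and $SL_2(\Z)$ act on $\TT$ by permuting this basis.

\begin{theoremintro}[see Theorem \ref{thm:main}]\label{thm:intro}
The skein algebra of the torus for the tilting modules of $G$ is isomorphic to $\TT^W$ over $\Z[q^{\pm1}]$. The isomorphism is $SL_2(\Z)$-equivariant, and it specializes to an isomorphism onto $(\TT\otimes k)^W$ for every commutative ring $k$ and every unit $q\in k$.
\end{theoremintro}

The sums over $W$-orbits form a basis of $\TT^W$, so \eqref{eq:torus} gives a product-to-sum formula in every type.

\begin{corollary}
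The skein algebra of the torus is a free $\Z[q^{\pm1}]$-module. It has a basis indexed by $\Lambda^2/W$ which is permuted by $SL_2(\Z)$ and has structure constants in $\mathbb N[q^{\pm1}]$. Every specialization to an integral domain has no zero divisors.
\end{corollary}

At a root of unity, Lusztig attaches to $G$ a second group $G^*$ whose quantum group is classical up to signs.

\begin{theoremintro}[see Theorems \ref{thm:frob} and \ref{thm:center}]\label{thm:roots}
Let $q$ be a root of unity in an algebraically closed field, and let $\Lambda_0=\{\lambda\in\Lambda: q^{2(\lambda,\Lambda)}=1\}$.
\begin{enumerate}
\item Assume Lusztig's condition \eqref{eq:lusztig}, which excludes only some small orders in the non-simply-laced types. For every oriented 3-manifold there is a Frobenius map from its $G^*$ skein module to its $G$ skein module. On links it is given by threading characters.
\item The skein algebra of the torus is finite over its center, which is spanned by the orbit sums indexed by $\Lambda_0^2/W$. A generic central character belongs to exactly one irreducible representation, and this has dimension $[\Lambda:\Lambda_0]$.
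\end{enumerate}
\end{theoremintro}

For $SL_2$, part (1) is due to Bonahon and Wong \cite{BW16}. For $SL_n$ it was conjectured by Bonahon and Higgins \cite{BH24}, and proved for $n=3$ by Higgins \cite{Hig24}. Kim, L\^e and Wang \cite{KLW25} proved it for stated $SL_n$ skein modules, but for a surface without boundary they pass to a quotient of the skein algebra. A Frobenius map for quantum character varieties of surfaces appears in \cite{GaJS19}. Part (2) is the analogue for the torus of the unicity theorem of \cite{FKL19}.

The proof of Theorem \ref{thm:intro} takes place in the annulus. We show that a strand of highest weight $\lambda$ has endomorphism algebra $R[\Lambda]^{W_\lambda}$ there, modulo strands of lower weight. The torus algebra is then assembled from these pieces, much as Elias and Lauda compute the trace of the Hecke category \cite{EL16}. To find the pieces we use the Borel subalgebra. The classical models are Bezrukavnikov's work on the nilpotent cone \cite{Bez03} and the decomposition of the derived category of a Borel subgroup by Samokhin and van der Kallen \cite{SvdK24}. Their geometric tools are not available for general $q$, and we replace them by formal arguments with Demazure functors and traces.

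The hypothesis on $G$ is needed, since the $PGL_2$ character variety of the torus is disconnected. The $PGL_2$ skein algebra is computed in \cite{EHSS26}.

\begin{question}
What is the integral skein algebra of the torus when the derived subgroup is not simply connected?
\end{question}

Section \ref{sec:setup} sets up the annulus and defines the map to $\TT$. Section \ref{sec:all} deduces Theorem \ref{thm:intro} from one proposition over a field, whose proof occupies Sections \ref{sec:demazure} and \ref{sec:traces}. Section \ref{sec:roots} treats roots of unity. The Appendix compares our answer with \cite{FG00} and \cite{MPS19}.

\section{Tilting modules and the annulus}\label{sec:setup}
In this section we describe the skein algebra of the torus algebraically and construct a homomorphism from it to the quantum torus.

\subsection{Notation and definitions}
Let $\alpha_i$ be the simple roots and $s_i$ the simple reflections. By the hypothesis on $G$ we can choose $\omega_i\in\Lambda$ with $\langle\omega_i,\alpha_j^\vee\rangle=\delta_{ij}$. Fix a $W$-invariant symmetric form $(\,,):\Lambda\times\Lambda\to\Z$ with $(\alpha_i,\alpha_i)>0$. Then $(\alpha_i,\alpha_i)=2(\alpha_i,\omega_i)$ is even, and we put $q_i=q^{(\alpha_i,\alpha_i)/2}$. We write $\le$ for the dominance order, $\nu^+$ for the dominant weight in $W\nu$, and $W_\lambda$ for the stabilizer of $\lambda$. Let
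\[
R=\Z[q^{\pm1}],\qquad S=R[\Lambda]=\bigoplus_{\nu\in\Lambda}Rz^\nu .
\]
For an $R$-algebra $k$, a subscript $k$ means extension of scalars. All fields below are $R$-algebras.

By a \emph{$G$-module} we mean a locally finite $\Lambda$-graded module for Lusztig's quantum group with divided powers $E_i^{(n)},F_i^{(n)}$ \cite{Lus93}. The braiding is normalized so that, for $m\in M_\mu$ and $n\in N_\nu$,
\begin{equation}\label{eq:braid}
c_{M,N}(m\otimes n)=q^{(\mu,\nu)}n\otimes m+(\text{terms whose $M$-factor has weight}<\mu).
\end{equation}
In the formula for $c_{M,N}$, only the $F$'s act on $M$ and only the $E$'s act on $N$.

Let $\cT$ be the category of \emph{tilting modules}. These are the $G$-modules of finite rank over $R$ which have both a filtration by Weyl modules and a filtration by dual Weyl modules. We use the following standard facts; see \cite[Chs.~27, 32]{Lus93}, \cite{Kan98} and \cite[\S4.1]{Rou08}.
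\begin{enumerate}
\item[(T1)] $\cT$ is a ribbon category, and its Hom modules are projective over $R$. For a field $k$ we have $\Hom(X,Y)_k=\Hom(X_k,Y_k)$ and $\Ext^{>0}(X_k,Y_k)=0$.
\item[(T2)] For each dominant $\lambda$ we can choose $T_\lambda\in\cT$ whose weights $\nu$ satisfy $\nu^+\le\lambda$, with those in $W\lambda$ of multiplicity one. Every object of $\cT$ is a summand of a sum of the $T_\lambda$.
\end{enumerate}
It follows that over a field $k$, the homotopy category $K^b(\cT_k)$ is equivalent to the bounded derived category of finite dimensional $G$-modules.

We write $\sk(M)$ for the skein module of $\cT$, and $\cS=\sk(T^2\times[0,1])$. Skein modules commute with extension of scalars and do not change when direct summands are adjoined. So over a field, $\sk(M)_k$ is the skein module of all tilting modules over $k$. The ribbon twist can be modified by signs, and our arguments apply to any choice.

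\subsection{The annular category}
We take $\cT$ to be small and strict, and often write $XY$ for $X\otimes Y$. For $X,X'\in\cT$ put
\begin{equation}\label{eq:An}
\bA_n(X,X')=\bigoplus_{Y_0,\dots,Y_n}\Hom(Y_0,Y_1)\otimes\cdots\otimes\Hom(Y_{n-1},Y_n)\otimes\Hom(Y_nX,X'Y_0).
\end{equation}
Each $\bA_n$ is a category. To compose, we tensor the two chains of maps, and we combine the last factors $f:Y_nX\to X'Y_0$ and $g:Y'_nX'\to X''Y'_0$ into
\[
(g\otimes1)(1\otimes f):Y_n'Y_nX\to X''Y'_0Y_0 .
\]
The Hochschild face and degeneracy maps respect composition. The shuffle product therefore gives a dg category $\bA$, concentrated in cohomological degrees $\le0$. The \emph{annular category} is $A=H^0\bA$.

The module $A(X,X')$ is spanned by maps $f:YX\to X'Y$. We picture a strand which enters colored $X$ and leaves colored $X'$, meeting a strand $Y$ that runs around an annulus. The gluing theorem for skein modules (\cite{Wal06}; see also \cite{GJS23,Coo23}), applied once in each direction of the torus, identifies $A$ with the skein category of the annulus and gives
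\begin{equation}\label{eq:hh}
\cS=HH_0(A)=\Big(\bigoplus_XA(X,X)\Big)\Big/\mathrm{span}\{ab-ba\}.
\end{equation}
The class $[X,Y,f]$ of $f:YX\to XY$ is the graph with a $(1,0)$ curve colored $Y$ and a $(0,1)$ curve colored $X$, meeting in the coupon $f$. Stacking two such graphs creates two crossings, so
\begin{equation}\label{eq:product}
[X,Y,f]\,[X',Y',f']=\big[XX',\,YY',\,(1\otimes c_{Y,X'}\otimes1)(f\otimes f')(1\otimes c_{X,Y'}^{-1}\otimes1)\big].
\end{equation}

\subsection{The map to the quantum torus}
Let $f:YX\to X'Y$ and $\mu\in\Lambda$. Write $f_{\nu,\mu}:Y_\nu\otimes X_\mu\to X'_\mu\otimes Y_\nu$ for the indicated block of $f$, and define
\[
h_\mu(f)=\sum_\nu z^\nu\tr_{Y_\nu}(f_{\nu,\mu}):X_\mu\otimes S\to X'_\mu\otimes S,
\]
using the ordinary partial trace. Since morphisms in $\cT$ preserve total weight, $h_\mu$ is a functor from $A$ to finitely generated projective $S$-modules.

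For $x=\sum x_{\nu,\mu}e_{\nu,\mu}\in\TT$ put $x_\mu=\sum_\nu x_{\nu,\mu}z^\nu\in S$.

\begin{definition}
The linear map $\hc:\cS\to\TT$ is given by $\hc(a)_\mu=\tr h_\mu(a)$ for $a\in A(X,X)$.
\end{definition}

This is a state sum of the kind used by Turaev \cite{Tur91} for the Homflypt skein.

\begin{lemma}\label{lem:hom}
The map $\hc$ is an algebra homomorphism. If $(a,b)$ is $(1,0)$, $(0,1)$ or $(1,1)$, it sends the $(a,b)$ curve colored $X$ to $\sum_\mu(\operatorname{rank}X_\mu)\,e_{a\mu,b\mu}$.
\end{lemma}
\begin{proof}
Choose weight bases, and consider the coefficient of $x\otimes x'\otimes y\otimes y'$ in the image of $y\otimes y'\otimes x\otimes x'$ under the coupon in \eqref{eq:product}. The map $f\otimes f'$ preserves the total weight of the unprimed factors. By \eqref{eq:braid}, each non-leading term of $c_{Y,X'}$ or of $c^{-1}_{X,Y'}$ lowers this weight. So only the leading terms contribute. If $x,y,x',y'$ have weights $\mu,\nu,\mu',\nu'$, these give the factor $q^{(\nu,\mu')-(\mu,\nu')}$ of \eqref{eq:torus}. The three curves are $[\one,X,\id]$, $[X,\one,\id]$ and $[X,X,\id]$, and their images can be read off from the definition.
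\end{proof}

\section{All coefficient rings}\label{sec:all}
Here we state the one result about the annulus that we need, and derive the main theorem from it.

\begin{definition}
For dominant $\lambda$, let $E_\lambda$ be the quotient of $A(T_\lambda,T_\lambda)$ by the span of the morphisms that factor through some $T_\mu$ with $\mu<\lambda$. Let $\bE_\lambda$ be the endomorphism complex of $T_\lambda$ in Drinfeld's dg quotient \cite{Dri04} of $\bA$ by these $T_\mu$.
\end{definition}

By construction, $\bE_\lambda$ is a complex of projective $R$-modules in degrees $\le0$, it commutes with extension of scalars, and $H^0\bE_\lambda=E_\lambda$. By (T2), the functor $h_\lambda$ induces a ring homomorphism $h_\lambda:E_\lambda\to S$.

\begin{proposition}\label{prop:key}
Let $k$ be a field. Then $(\bE_\lambda)_k$ has cohomology only in degree zero. The map $h_\lambda:(E_\lambda)_k\to S_k$ is injective, and it makes $S_k$ a finitely generated projective $(E_\lambda)_k$-module of rank $|W_\lambda|$.
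\end{proposition}
\begin{proof}
See Section \ref{sec:keyproof}. Nothing in the rest of the present section is used there.
\end{proof}

Call a finite set $\pi$ of dominant weights \emph{saturated} if it contains every dominant weight below one of its members. Let $\cS^\pi$ be the span in $\cS$ of the $A(T_\mu,T_\mu)$ with $\mu\in\pi$. These submodules exhaust $\cS$, by (T2) and \eqref{eq:hh}. If $\lambda$ is maximal in $\pi$ and $\pi'=\pi\setminus\{\lambda\}$, then $h_\lambda$ factors as
\begin{equation}\label{eq:triangular}
E_\lambda\twoheadrightarrow\cS^\pi/\cS^{\pi'}\xrightarrow{\ a\,\mapsto\,\hc(a)_\lambda\ }S .
\end{equation}
The first map exists because $ab=ba$ in $HH_0$, and the second because $\lambda$ is not a weight of $T_\mu$ for $\mu\in\pi'$. This holds over any coefficient ring. If all the $h_\lambda$ are injective over that ring, then the first map is an isomorphism, and induction on $\pi$ shows that $\hc$ is injective.

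\begin{lemma}\label{lem:invariant}
The image of $\hc$ lies in $\TT^W$, and $\hc$ commutes with $SL_2(\Z)$.
\end{lemma}
\begin{proof}
Since $\TT$ is free over $R$, we may work over $k=\Q(q)$, which we drop from the notation. By Proposition \ref{prop:key}, $\hc$ is injective and we may regard $E_\lambda$ as a subring of $S$. Let $\cS_0\subset\cS$ be the subalgebra generated by the colored $(1,0)$ and $(0,1)$ curves. We identify the span of the colored $(1,0)$ curves with $S^W$. We claim that
\begin{equation}\label{eq:dense}
\text{for each $a\in\cS$ there is a nonzero $r\in S^W$ with $ra\in\cS_0$.}
\end{equation}

Take $a\in\cS^\pi$ and $\lambda,\pi'$ as above. Let $\tau$ be the automorphism $z^\nu\mapsto q^{(\nu,\lambda)}z^\nu$ of $S$. By \eqref{eq:product}, multiplication by $r\in S^W$ on the left or right preserves $\cS^\pi$. By \eqref{eq:torus}, it multiplies $\hc(a)_\lambda$ by $\tau(r)$ or $\tau^{-1}(r)$ respectively. Let $C$ be the ring generated by $\tau(S^W)$ and $\tau^{-1}(S^W)$. Starting from the $(0,1)$ curve colored $T_\lambda$, we see that each element of $C$ is $\hc(b)_\lambda$ for some $b\in\cS_0\cap\cS^\pi$. In particular $C\subset E_\lambda$.

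By Galois theory, $\Frac C$ is the fixed field of $\tau W\tau^{-1}\cap\tau^{-1}W\tau$ in $\Frac S$. We have
\[
\tau^{\pm1}w\tau^{\mp1}(z^\nu)=q^{\pm(w\nu-\nu,\lambda)}z^{w\nu},
\]
so this intersection is $W_\lambda$. The rank in Proposition \ref{prop:key} now forces $\Frac E_\lambda=\Frac C$. As $C$ is integral over $\tau(S^W)$, there is a nonzero $r\in S^W$ with $\tau(r)\hc(a)_\lambda\in C$. Then $ra\in\cS_0+\cS^{\pi'}$ by \eqref{eq:triangular}, and \eqref{eq:dense} follows by induction on $\pi$.

The ring $\TT$ has no zero divisors. So by \eqref{eq:dense}, two injective homomorphisms $\cS\to\TT$ that agree on $\cS_0$ are equal. By Lemma \ref{lem:hom} this applies to $\hc$ and $w\circ\hc$ for $w\in W$. It also applies to $\hc\circ\gamma$ and $\gamma\circ\hc$, when $\gamma$ is a Dehn twist that fixes one of $(1,0)$ and $(0,1)$ and sends the other to $(1,1)$. These two twists generate $SL_2(\Z)$.
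\end{proof}

\begin{theorem}\label{thm:main}
The maps $h_\lambda:E_\lambda\to S^{W_\lambda}$ and $\hc:\cS\to\TT^W$ are isomorphisms of $R$-algebras. For every commutative $R$-algebra $k$, the map $\hc$ induces an $SL_2(\Z)$-equivariant isomorphism $\cS_k\cong(\TT_k)^W$.
\end{theorem}
\begin{proof}
The rings $S^{W_\lambda}$ and $\TT^W$ have bases of orbit sums, so they commute with extension of scalars. It is therefore enough to prove the first sentence. By Lemma \ref{lem:invariant}, $h_\lambda$ takes values in $S^{W_\lambda}$.

Let $k$ be a field and $E=(E_\lambda)_k\subset S_k^{W_\lambda}$. By Proposition \ref{prop:key}, $S_k$ is faithfully flat over $E$, so $E=S_k\cap\Frac E$. Its rank is $|W_\lambda|$, so $\Frac E=(\Frac S_k)^{W_\lambda}$. Hence $E=S_k^{W_\lambda}$.

Let $K$ be the cone of $\bE_\lambda\to S^{W_\lambda}$. It is a complex of flat $R$-modules, and we have just shown that $K_k$ is acyclic for every field $k$. Suppose that $K$ is not acyclic, and let $\mathfrak p$ be an ideal which is maximal among those with $K/\mathfrak pK$ not acyclic. Filtering $R/\mathfrak p$ by quotients by prime ideals shows that $\mathfrak p$ is prime. By maximality, each nonzero element of $R/\mathfrak p$ acts invertibly on $H^*(K/\mathfrak pK)$. So this cohomology equals $H^*(K_k)=0$ for $k=\Frac(R/\mathfrak p)$, a contradiction.

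Thus $E_\lambda\cong S^{W_\lambda}$, and $\hc$ is injective by \eqref{eq:triangular}. Finally, suppose that $x\in\TT^W$ has $x_\mu=0$ for $\mu^+\notin\pi$, with $\pi$ saturated, and let $\lambda\in\pi$ be maximal. Then $x_\lambda\in S^{W_\lambda}$, so $x_\lambda=h_\lambda(a)$ for some $a\in A(T_\lambda,T_\lambda)$. The invariant element $x-\hc(a)$ satisfies the same condition for $\pi\setminus\{\lambda\}$. By induction, $\hc$ is surjective.
\end{proof}

\section{Demazure functors}\label{sec:demazure}
In this section and the next we work over a field $k$, and write $\cT,\bA,A,S,E_\lambda,\bE_\lambda$ for their extensions to $k$. Our first goal is to build the identity functor of the derived category of the Borel subalgebra out of functors that factor through $G$-modules.

\subsection{Induction}
A \emph{$B$-module} is a locally finite $\Lambda$-graded module for the algebra generated by all the $F_j^{(n)}$. For a \emph{$P_i$-module} we add the operators $E_i^{(n)}$. We write $k_\nu$ for the one dimensional $B$-module of weight $\nu$, and also for the functor $k_\nu\otimes-$. If $\langle\nu,\alpha_i^\vee\rangle=0$, then $k_\nu$ is a $P_i$-module.

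For $H=B,P_i,G$, the $H$-modules are the comodules of a Hopf algebra. So the tensor product of an injective with any module is injective. Restriction to $B$ has a right adjoint $\Ind$, which preserves injectives and commutes with tensoring by $H$-modules on either side (the \emph{tensor identity}).

Let $\cB,\cP_i,\cG$ be the dg categories of bounded below complexes of injective $B$-, $P_i$- and $G$-modules with finite dimensional total cohomology. We bound cardinalities to make them small. They are models for the bounded derived categories, and we identify a module with an injective resolution of it. Let $I_H$ be an injective resolution of the trivial $H$-module, and put $\Res Z=I_B\otimes Z$.

The category $\cT$ acts on these dg categories by tensoring on the right. From now on, a \emph{functor} is a dg functor of $\cT$-module categories. A \emph{map} of functors is a closed natural transformation of degree zero that respects the action. We write $F\simeq F'$ if $F$ and $F'$ are joined by a chain of maps which are quasi-isomorphisms on every object; for example $\Id\simeq I_B\otimes-$. By Mac Lane's coherence theorem we may treat all actions and functors as strict.

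The \emph{Demazure functor} is $D_i=\Res\Ind_B^{P_i}$, and we let $N_i$ be the cone of the counit $D_i\to I_B\otimes-\simeq\Id$. For a word $\ww=(i_1,\dots,i_l)$ put $D_\ww=D_{i_1}\cdots D_{i_l}$. Its \emph{Demazure product} is the element of $W$ obtained by multiplying the $s_{i_j}$ from left to right, omitting each factor that would lower the length. We need three known facts.
\begin{enumerate}
\item[(D1)] $\Ext^*_B(k_\mu,k_\nu)$ is zero unless $\nu\le\mu$, and it is $k$ if $\nu=\mu$.
\item[(D2)] Let $n=\langle\nu,\alpha_i^\vee\rangle$. If $n\ge0$, then $D_ik_\nu$ is a module with weights $\nu,\nu-\alpha_i,\dots,s_i\nu$ which maps onto $k_\nu$. If $n=-1$, it is zero. If $n\le-2$, it is a module placed in degree one, with weights $\nu+\alpha_i,\dots,s_i\nu-\alpha_i$. All multiplicities are one.
\item[(D3)] For dominant $\lambda$, the complex $\Ind_B^Gk_\lambda$ is the dual Weyl module $\nabla(\lambda)$. The natural map $\nabla(\lambda)\simeq D_\ww\nabla(\lambda)\to D_\ww k_\lambda$ identifies $D_\ww k_\lambda$ with a quotient module of $\nabla(\lambda)$, dual to a Demazure module. This quotient depends only on the Demazure product of $\ww$.
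\end{enumerate}
Fact (D1) follows from the weights of the cobar complex, and (D2) is in \cite[\S4]{APW91}. Fact (D3) is the quantum form of the theorems of Kempf and Demazure \cite[\S\S3, 5]{RH03}, \cite{Woo97}. It holds for all $k$ and $q$, because it rests on a filtration of the Demazure modules that is defined over $\Z[q^{\pm1}]$ by Kashiwara's global bases. Taking the weight to be zero and using the tensor identity gives $\Ind\Res\simeq\Id$, for both $P_i$ and $G$.

\subsection{Generators}
The next lemma is a version of an argument of Steinberg and Ananyevskiy; compare \cite{SvdK24}. With (D3), it also shows that $\Ind_B^G$ maps $\cB$ to $\cG$.

\begin{lemma}\label{lem:generate}
The modules $k_\lambda\otimes X$, with $\lambda$ dominant and $X\in\cT$, generate $\cB$ as a triangulated category.
\end{lemma}
\begin{proof}
The subcategory they generate is stable under $\cT$, and we must show that it contains each $k_\nu$. Choose a $W$-invariant Euclidean norm on $\Lambda\otimes\mathbb R$. Let $\kappa=h\sum\omega_i$, where $h$ is the largest height of a coroot. We induct on $|\nu-\kappa|$. Write $\nu-\kappa=x\delta$ with $x\in W$ and $\delta$ dominant. If $\langle\delta,\alpha_i^\vee\rangle\le1$ for all $i$, then $\nu$ is dominant and we are done.

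Otherwise choose $i$ with $\langle\delta,\alpha_i^\vee\rangle\ge2$, and put $\delta'=\delta-\omega_i$ and $\nu'=\kappa+x\delta'$. Then $\nu'$ is closer to $\kappa$ than $\nu$ is, after replacing $\omega_i$ by its projection to the span of the roots. We therefore measure all distances after this projection; the possible distances still form a discrete set. By induction, $k_{\nu'}\otimes T_{\omega_i}$ is in the subcategory. It has $\nu$ as a weight of multiplicity one. Its other weights are $\kappa+x(\delta'+\omega_i-\beta)$, where $\beta>0$ and $|\omega_i-\beta|\le|\omega_i|$. The last inequality forces $\beta$ to involve $\alpha_i$, so $\beta$ pairs positively with $\delta'$. Hence $|\delta'+\omega_i-\beta|<|\delta|$. These weights are in the subcategory by induction, and so $k_\nu$ is too.
\end{proof}

\begin{lemma}\label{lem:demazure}
Let $\ww$ be a word with Demazure product $w$.
\begin{enumerate}
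\item $N_i$ takes values in $k_{-\omega_i}\otimes\Res\cP_i$, and $D_i$ vanishes on this subcategory.
\item If $ws_i<w$, then $D_\ww D_i\simeq D_\ww$.
\item If $w$ is the longest element $w_0$, then $D_\ww\simeq\Res\Ind_B^G$.
\end{enumerate}
\end{lemma}
\begin{proof}
The vanishing in (1) follows from (D2) and the tensor identity. The subcategories $\Res\cP_i$ and $k_{-\omega_i}\otimes\Res\cP_i$ together contain all $k_\nu$ with $\langle\nu,\alpha_i^\vee\rangle\in\{0,-1\}$. They are stable under right tensoring with the $P_i$-module $\Ind k_{\omega_i}$, whose weights are $\omega_i$ and $\omega_i-\alpha_i$. So they generate $\cB$. The functor $N_i$ vanishes on the first and is the identity on the second, which is triangulated because $\Res$ is fully faithful. This proves (1).

For (2) and (3), put $D=\Res\Ind_B^G$ and consider the maps
\[
D_\ww D_i\to D_\ww,\qquad D\leftarrow D_\ww D\to D_\ww
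\]
given by the counits. Under the respective hypotheses, (D3) says that they are quasi-isomorphisms on each dominant $k_\lambda$. Now apply Lemma \ref{lem:generate}.
\end{proof}

\subsection{The identity functor}
Let $\cI$ be the smallest class of functors $\cB\to\cB$ such that
\begin{itemize}
\item $\cI$ contains all composites $\cB\to\cG\to\cB$ and is closed under $\simeq$;
\item if $u:F\to F'$ is a map and two of $F,F',\cone(u)$ lie in $\cI$, so does the third.
\end{itemize}
This class is stable under composition with any functor, on either side.

\begin{proposition}\label{prop:identity}
The identity functor lies in $\cI$. Hence so does every functor $\cB\to\cB$.
\end{proposition}
\begin{proof}
We show that $D_\ww\in\cI$ for every word, by descending induction on the length of its Demazure product $w$. The empty word then gives the identity. The case $w=w_0$ is Lemma \ref{lem:demazure}(3).

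In general, let $J=\{j:ws_j>w\}$ and $\omega=\sum_{j\in J}\omega_j$. We claim that $D_\ww k_\omega N_i\in\cI$ for every $i$. If $i\in J$, then $k_\omega N_i$ takes values in $\Res\cP_i$ by Lemma \ref{lem:demazure}(1). So
\[
D_\ww k_\omega N_i\simeq D_\ww D_ik_\omega N_i,
\]
and $D_\ww D_i\in\cI$ by induction. If $i\notin J$, the same equivalence holds by Lemma \ref{lem:demazure}(2). In this case $k_\omega N_i$ takes values in $k_{-\omega_i}\otimes\Res\cP_i$, so the right hand side is zero. This proves the claim.

It follows that for any functor $F$, if $D_\ww k_\omega D_iF$ lies in $\cI$, then so does $D_\ww k_\omega F$. Let $\ww_0$ be a reduced word for $w_0$. Then $D_\ww k_\omega D_{\ww_0}\in\cI$, and removing the letters of $\ww_0$ one at a time gives $D_\ww k_\omega\in\cI$. Composing with $k_{-\omega}$ gives $D_\ww\in\cI$.
\end{proof}

\section{Traces}\label{sec:traces}
We now turn functors into modules over the annular category, and use them to prove Proposition \ref{prop:key}. At $q=1$, the modules $\Pi(k_\nu)$ below correspond to the direct images of line bundles under the Grothendieck--Springer map.

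\subsection{The trace of a functor}
Let $\cM$ be a dg category with a right action of $\cT$, and let $F:\cM\to\cM$ be a functor. For $X\in\cT$, let $\Tr(F)(X)$ be the Hochschild complex with $n$th term
\[
\bigoplus_{Z_0,\dots,Z_n\in\cM}\Hom(Z_0,Z_1)\otimes\cdots\otimes\Hom(Z_{n-1},Z_n)\otimes\Hom(Z_nX,FZ_0).
\]
The rule that defines composition in \eqref{eq:An} makes $\Tr(F)$ a right dg module over $\bA$. A functor $\Phi:\cM\to\cN$ and a map $\Phi F\to F'\Phi$ induce a map of $\bA$-modules $\Phi_*:\Tr(F)\to\Tr(F')$. The construction $\Tr$ takes cones to cones and $\simeq$ to quasi-isomorphisms. By Morita invariance, we may compute $\Tr(F)(X)$ using only objects $Z_j$ from a set that generates $\cM$.

We need the cyclicity and additivity of Hochschild homology (compare \cite{Kel98}). We recall the proofs, to check that they respect the action of $\bA$.

\begin{lemma}\label{lem:trace}
Let $\cM$ and $\cN$ be among the categories $\cB,\cP_i,\cG$.
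\begin{enumerate}
\item For functors $\Phi:\cM\to\cN$ and $\Psi:\cN\to\cM$, the map $\Phi_*:\Tr(\Psi\Phi)\to\Tr(\Phi\Psi)$ is a quasi-isomorphism.
\item For a map $u:\Phi\to\Phi'$ of functors $\cM\to\cN$, we have $\cone(u)_*=\Phi'_*-\Phi_*$ as morphisms $\Tr(\Id_\cM)\to\Tr(\Id_\cN)$ in the derived category of $\bA$-modules. If $\Phi\simeq\Phi'$, then $\Phi_*=\Phi'_*$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map is $\bA$-linear, so we may fix $X$. Consider the double bar complex built from chains $Z_0\to\dots\to Z_n$ in $\cM$, chains $Z'_0\to\dots\to Z'_m$ in $\cN$, and morphisms $Z'_m\to\Phi Z_0$ and $Z_nX\to\Psi Z'_0$. Composing the second chain gives a map $p$ to $\Tr(\Psi\Phi)(X)$, and composing the first gives a map $p'$ to $\Tr(\Phi\Psi)(X)$. Both are quasi-isomorphisms, by the Yoneda lemma and the existence of duals in $\cT$. The concatenated chain $Z'_0\to\dots\to Z'_m\to\Phi Z_0\to\dots\to\Phi Z_n$ gives a homotopy between $\Phi_*p$ and $p'$.

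(2) Let $\cN'$ be the dg category whose objects are the closed degree zero morphisms $Z\to Z'$ in $\cN$. Its morphisms are the morphisms between cones that preserve the subcomplexes $Z'$. The category $\cT$ acts on $\cN'$, and we have the source, target and cone functors $s,t,c:\cN'\to\cN$. The objects $Z\to0$ and $0\to Z$ generate $\cN'$. Both families are stable under $\cT$, and there are no morphisms from the second to the first. So their inclusions induce a quasi-isomorphism $\Tr(\Id_\cN)^{\oplus2}\to\Tr(\Id_{\cN'})$ of $\bA$-modules.

Checking on the two summands gives $c_*=t_*+[1]_*s_*$. A functor with contractible values induces zero, since a category of contractible objects has acyclic trace. Composing with the functor $Z\mapsto\id_Z$ therefore gives $[1]_*=-1$. Composing with $Z\mapsto u_Z$ gives the formula. The last assertion is the case in which $\cone(u)$ is contractible.
\end{proof}

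Write $\widehat X=\bA(-,X)$, and let $\cK$ be the triangulated category of perfect $\bA$-modules, that is, the thick subcategory generated by the $\widehat X$. Since $\bA$ lies in degrees $\le0$, we have
\begin{equation}\label{eq:bounded}
\Hom_\cK(Q,Q'[j])=0\quad\text{for $j\gg0$, for any fixed $Q,Q'\in\cK$.}
\end{equation}

\begin{lemma}\label{lem:perfect}
If $F$ is a functor $\cG\to\cG$ with $F(I_G)\simeq X\in\cT$, then $\Tr(F)\cong\widehat X$. The trace of any functor $\cG\to\cG$ or $\cB\to\cB$ is perfect.
\end{lemma}
\begin{proof}
The objects $I_G\otimes Y$ with $Y\in\cT$ generate $\cG$. By (T1), we may compute $\Tr(F)$ using only chains of morphisms that come from $\cT$. The resulting $\bA$-submodule depends only on the object $F(I_G)$, and it is an exact functor of this object. For $F(I_G)\simeq X$ it is quasi-isomorphic to \eqref{eq:An}. Since $\cT$ generates $\cG$, it is always perfect. The statement for $\cB$ follows from Proposition \ref{prop:identity} and Lemma \ref{lem:trace}(1).
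\end{proof}

\subsection{Modules from the Borel subalgebra}
For $M$ in the bounded derived category of $B$-modules, let $\Pi(M)\in\cK$ be the trace of the functor $M\otimes-$ on $\cB$. For a complex $M$ of $P_i$-modules, let $\Pi_i(M)$ be the trace of $M\otimes-$ on $\cP_i$. These are exact functors of $M$.

\begin{lemma}\label{lem:summand}
$\Pi_i(M)$ is a direct summand of $\Pi(M)$. Similarly, $\Res_*:\widehat\one\to\Pi(\one)$ is split injective.
\end{lemma}
\begin{proof}
The functor $\Res$, with a homotopy equivalence $I_B\otimes M\to M\otimes I_B$, induces a map $\Pi_i(M)\to\Pi(M)$. The functor $\Ind$, with the tensor identity, induces a map back. The composite is induced by the quasi-equivalence $\Ind\Res$, so it is a quasi-isomorphism. The same argument works for $G$.
\end{proof}

\begin{lemma}\label{lem:top}
Suppose that no weight of $X\in\cT$ is strictly greater than $\lambda$. Then $\Pi(k_\lambda)(X)$ has cohomology only in degree zero, where it is $\Hom_k(X_\lambda,S)$. The algebra $A(X,X)$ acts on it through $h_\lambda$.
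\end{lemma}
\begin{proof}
We compute with the generators $k_\nu$. By (D1), the term indexed by $k_{\nu_0},\dots,k_{\nu_n}$ is acyclic unless
\[
\nu_0\ge\nu_1\ge\dots\ge\nu_n\quad\text{and}\quad\nu_n+\xi\ge\lambda+\nu_0
\]
for some weight $\xi$ of $X$. This forces $\xi=\lambda$ and $\nu_0=\dots=\nu_n$. So each $\nu\in\Lambda$ contributes one copy of $X_\lambda^*$, in degree zero.

To identify the action, apply the forgetful functor from $\cB$ to complexes of $\Lambda$-graded vector spaces with finite dimensional cohomology. On that category, the trace of $k_\lambda\otimes-$ takes the value $\Hom_k(X_\lambda,S)$ on every $X$. The identification sends $g:ZX\to k_\lambda Z$ to the sum over $\nu$ of $z^\nu$ times the partial trace of $g$ over $Z_\nu$. So $A$ acts there through $h_\lambda$. The forgetful functor induces an $\bA$-linear map, and the first paragraph shows that it is a quasi-isomorphism on the given $X$.
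\end{proof}

The use of additivity in the next proof is modelled on Panin's computation of the $K$-theory of twisted flag varieties \cite{Pan94}.

\begin{lemma}\label{lem:free}
For $Y\in\cT$ we have $\Pi(Y)\cong\widehat Y^{\oplus|W|}$.
\end{lemma}
\begin{proof}
First let $Y=\one$. By Proposition \ref{prop:identity} and Lemma \ref{lem:trace}(2), the identity of $\Pi(\one)=\Tr(\Id_\cB)$ is an integer combination of morphisms that factor through $\Tr(\Id_\cG)\cong\widehat\one$. So $\Pi(\one)$ is a summand of a finite sum of copies of $\widehat\one$.

By Lemma \ref{lem:top} we have $\Hom_\cK(\widehat\one,\Pi(\one))=S$, and by Lemma \ref{lem:summand} the map $h_0:A(\one,\one)\to S$ is injective. Its image is spanned by the graded traces of endomorphisms of tilting modules. These are $W$-invariant and include the characters of the $T_\lambda$, so the image is $S^W$. By the Pittie--Steinberg theorem \cite{Ste75}, $S$ is free of rank $|W|$ over $S^W$. A basis defines a morphism $\widehat\one^{\oplus|W|}\to\Pi(\one)$ which becomes an isomorphism under $\Hom_\cK(\widehat\one,-)$. Both sides are summands of sums of copies of $\widehat\one$, so it is an isomorphism. The element $z^\nu\in S$ is the morphism $(k_\nu\Res)_*$, so the components of this isomorphism are linear combinations of such morphisms.

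For general $Y$, let $\rho_Y$ be the functor $Z\mapsto Z\otimes Y$ on $\cG$ or $\cB$, made compatible with $\cT$ by the braiding. Every functor commutes with $\rho_Y$. So the same linear combinations define an $\bA$-linear map
\[
\Tr(\rho_Y|_\cG)^{\oplus|W|}\to\Tr(\rho_Y|_\cB).
\]
Its value on $X$ is the value of the previous map on $X\otimes Y^*$, so it is a quasi-isomorphism. The source is $\widehat Y^{\oplus|W|}$ by Lemma \ref{lem:perfect}. The braiding $c_{Z,Y}$ is defined for any $B$-module $Z$, and it identifies $\rho_Y$ with $Y\otimes-$ on $\cB$. So the target is $\Pi(Y)$.
\end{proof}

\begin{lemma}\label{lem:reflect}
Let $n=\langle\nu,\alpha_i^\vee\rangle>0$, and let $\cK'\subset\cK$ be a thick subcategory containing $\Pi(k_{\nu-j\alpha_i})$ for $0<j<n$. Then $\Pi(k_\nu)\cong\Pi(k_{s_i\nu})$ in $\cK/\cK'$.
\end{lemma}
\begin{proof}
Call a finite dimensional $P_i$-module \emph{interior} if its weights are among the $\nu-j\alpha_i$ with $0<j<n$. By Lemma \ref{lem:summand}, $\Pi_i$ takes interior modules into $\cK'$.

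Write $\omega=\omega_i$ and $\Ind=\Ind_B^{P_i}$. By Lemma \ref{lem:demazure}(1) we have $N_i\simeq k_{-\omega}\Res\Ind k_\omega N_i$. For any weight $\xi$, take traces in the triangle $k_\xi D_i\to k_\xi\to k_\xi N_i$. Lemma \ref{lem:trace}(1) and the tensor identity turn the result into a triangle
\[
\Pi_i(\Ind k_\xi)\to\Pi(k_\xi)\to\Pi_i(M_\xi),\qquad\text{where }\Res M_\xi\simeq k_\omega\otimes N_i(k_{\xi-\omega}).
\]
Now use (D2). For $\xi=\nu$, the module $\Ind k_\xi$ has weights $\nu,\dots,s_i\nu$, and $M_\xi$ is a shift of an interior module. For $\xi=s_i\nu$, the complex $\Ind k_\xi$ is a shift of an interior module, and $M_\xi$ is a module in degree zero with weights $s_i\nu,\dots,\nu$.

All multiplicities are one. So $\Ind k_\nu$ and $M_{s_i\nu}$ each have the simple $P_i$-module $L$ of highest weight $\nu$ as a composition factor once, and their other factors are interior. Hence both $\Pi(k_\nu)$ and $\Pi(k_{s_i\nu})$ are isomorphic to $\Pi_i(L)$ in $\cK/\cK'$.
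\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:keyproof}
Let $\cK_{<\lambda}$ and $\cK_{\le\lambda}$ be the thick subcategories generated by the $\widehat T_\mu$ with $\mu<\lambda$ and $\mu\le\lambda$ respectively. We prove the proposition by induction on $\lambda$, together with the statement
\begin{equation}\label{eq:induction}
\Pi(k_\nu)\in\cK_{\le\lambda}\quad\text{for all }\nu\in W\lambda.
\end{equation}
Put $\overline\cK=\cK/\cK_{<\lambda}$, $Q=\Pi(k_\lambda)$ and $m=|W\lambda|$. By \cite{Dri04} we have $H^j\bE_\lambda=\Hom_{\overline\cK}(\widehat T_\lambda,\widehat T_\lambda[j])$.

By Lemma \ref{lem:top}, there are no nonzero morphisms from $\cK_{<\lambda}$ to $Q$. So morphisms into shifts of $Q$ are the same in $\cK$ and in $\overline\cK$. The same lemma gives
\begin{equation}\label{eq:homS}
\Hom_{\overline\cK}(\widehat T_\lambda,Q[j])=\begin{cases}S&j=0,\\0&j\ne0,\end{cases}
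\end{equation}
where $E_\lambda$ acts through $h_\lambda$.

By induction, $\Pi(k_\nu)$ is zero in $\overline\cK$ whenever $\nu^+<\lambda$. Lemma \ref{lem:reflect} then shows that $\Pi(k_\nu)\cong Q$ in $\overline\cK$ for all $\nu\in W\lambda$. Filter $T_\lambda$ by one dimensional $B$-modules and apply Lemma \ref{lem:free}. We find that in $\overline\cK$, the object $\widehat T_\lambda^{\oplus|W|}\cong\Pi(T_\lambda)$ is an iterated extension of $m$ copies of $Q$.

We claim that these extensions split. By \eqref{eq:bounded} there is a largest $d$ with $\Hom(Q,Q[d])\ne0$. The long exact sequences show that $\Hom(N,Q[d])\neq0$ for every iterated extension $N$ of copies of $Q$. Taking $N=\widehat T_\lambda^{\oplus|W|}$ and using \eqref{eq:homS} gives $d=0$. So $\Hom(Q,Q[1])=0$, and
\[
\widehat T_\lambda^{\oplus|W|}\cong Q^{\oplus m}\quad\text{in }\overline\cK .
\]
This proves \eqref{eq:induction}. Applying $\Hom_{\overline\cK}(\widehat T_\lambda,-[j])$ shows that $H^j\bE_\lambda=0$ for $j\ne0$, and that
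\[
E_\lambda^{\oplus|W|}\cong S^{\oplus m}
\]
as right $E_\lambda$-modules. The left side is faithful, so $h_\lambda$ is injective. Also $S$ is finitely generated and projective, of rank $|W|/m=|W_\lambda|$. \qed

\section{Roots of unity}\label{sec:roots}
In this section $k$ is a field, and we prove Theorem \ref{thm:roots}. A module pulled back along Lusztig's Frobenius map is usually not tilting, so we first show how to color skeins by arbitrary modules.

\subsection{Coloring by complexes}
By \emph{threading} a framed knot with $p\in\Z[\Lambda]^W$, we mean expanding $p$ in characters of tilting modules and taking the corresponding combination of colorings. Let $\sk^{\mathrm{all}}(M)$ be the skein module for the ribbon category of all finite dimensional $G$-modules over $k$. The following is a version of the Hopf trace formula for ribbon graphs.

\begin{proposition}\label{prop:euler}
For every oriented 3-manifold $M$, the map $\sk(M)_k\to\sk^{\mathrm{all}}(M)$ has a left inverse $\chi$ which is compatible with embeddings and disjoint unions. It replaces a closed component colored $V$ by the same component threaded with the character of $V$.
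\end{proposition}
\begin{proof}
Bounded graded objects of $\cT_k$ form a ribbon category, with the Koszul sign rule. Its objects are sums of objects $X\otimes L$, where $X\in\cT_k$ and $L$ is a graded vector space. Given a graph with edges colored $X\otimes L$ and coupons colored $f\otimes g$, take the graph colored by the $X$ and $f$, and multiply it by the scalar obtained by contracting the tensors $g$ along the edges. This scalar does not depend on the embedding of the graph, because graded vector spaces form a symmetric category with trivial twist. The rule respects the skein relations. By forgetting differentials, we get a map $\chi$ to $\sk(M)_k$ from the skein module of bounded complexes in $\cT_k$ and chain maps. A closed component colored by a complex $C$ becomes $\sum_n(-1)^nC^n$.

We claim that $\chi(\Gamma)=0$ if some coupon of $\Gamma$ has the form $dh+hd$. Extend scalars to the exterior algebra on generators $\varepsilon$ and $\eta$ of degrees $-1$ and $1$. The rule above still makes sense for coupons of total degree zero. Let $\Gamma'$ be $\Gamma$ with the coupon $dh+hd$ replaced by $\eta h$. On each complex, $g=1+\varepsilon d$ is an automorphism of degree zero, and these are compatible with tensor products and duals. Inserting $gg^{-1}$ on every edge shows that $\chi(\Gamma')$ is unchanged when all coupons are conjugated by $g$. This conjugation fixes chain maps, and it sends $\eta h$ to $\eta h-\varepsilon\eta(dh+hd)$. Hence $\varepsilon\eta\,\chi(\Gamma)=0$, which proves the claim.

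So $\chi$ is defined on the skein module of $K^b(\cT_k)$. This ribbon category is equivalent to the bounded derived category, which receives a ribbon functor from the finite dimensional modules. The composite is the required map. Its last property holds because tilting modules over a field are determined by their characters.
\end{proof}

\subsection{The Frobenius map}
Let $q\in k$ be a root of unity and let $l_i$ be the order of $q_i^2$. Put
\[
\Lambda^*=\{\lambda\in\Lambda:\langle\lambda,\alpha_i^\vee\rangle\in l_i\Z\text{ for all }i\},\qquad\Lambda_0=\{\lambda\in\Lambda:q^{2(\lambda,\Lambda)}=1\}.
\]
Let $G^*$ be the group with weight lattice $\Lambda^*$, simple roots $l_i\alpha_i$ and simple coroots $\alpha_i^\vee/l_i$, with the restricted form. It has Weyl group $W$ and fundamental weights $l_i\omega_i$, and its parameters $q_i^{l_i^2}$ are $\pm1$. Its root lattice lies in $\Lambda_0$, and $\Lambda_0\subset\Lambda^*$. Assume that
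\begin{equation}\label{eq:lusztig}
l_i>-\langle\alpha_j,\alpha_i^\vee\rangle\quad\text{whenever $i\ne j$ and $l_j\ge2$.}
\end{equation}
This always holds in simply laced types, and it holds in all types if every $l_i\ge4$. By \cite[\S35.1]{Lus93}, a $G^*$-module $X$ then becomes a $G$-module $X^{\Fr}$. Here $E_i^{(n)}$ and $F_i^{(n)}$ act as $E_i^{(n/l_i)}$ and $F_i^{(n/l_i)}$ if $l_i$ divides $n$, and as zero otherwise. The functor $X\mapsto X^{\Fr}$ is monoidal and fully faithful.

Apart from the factor $q^{(\mu,\nu)}$, the $R$-matrix is a product over the positive roots $\beta$ of series whose $n$th terms are multiples of
\[
(q_\beta-q_\beta^{-1})^nF_\beta^n\otimes E_\beta^{(n)}=(q_\beta-q_\beta^{-1})^nF_\beta^{(n)}\otimes E_\beta^n;
\]
see \cite[Ch.~8]{Jan96}. If $q_\beta^2\ne1$, then $\beta$ is not in the root lattice of $G^*$, so $E_\beta$ and $F_\beta$ act as zero on $X^{\Fr}$. Thus the braiding of $X^{\Fr}$ with any module, in either order, is $q^{(\mu,\nu)}$ times the flip. The braiding of $G^*$ has the same form, so the functor is braided. We give $G^*$-modules the twist inherited from $G$, and write $\sk^*(M)$ for the skein module of tilting $G^*$-modules over $k$.

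\begin{theorem}\label{thm:frob}
Assume \eqref{eq:lusztig}. For every oriented 3-manifold $M$ there is a linear map
\[
\Fr:\sk^*(M)\to\sk(M)_k,
\]
compatible with embeddings, which is an algebra map for thickened surfaces.
\begin{enumerate}
\item It sends a link colored by modules $X_j$ to the same link threaded with their characters, regarded as elements of $\Z[\Lambda^*]^W\subset\Z[\Lambda]^W$.
\item A knot threaded with an element of $\Z[\Lambda_0]^W$ can be passed through the rest of any graph without changing the class in $\sk(M)_k$.
\item For the torus, $\Fr$ is the inclusion of the span of the orbit sums indexed by $(\Lambda^*)^2/W$ into $\TT_k^W$.
\end{enumerate}
\end{theorem}
\begin{proof}
The ribbon functor $X\mapsto X^{\Fr}$ induces a map $\sk^*(M)\to\sk^{\mathrm{all}}(M)$, and we compose it with $\chi$. Proposition \ref{prop:euler} gives the compatibilities and (1).

The ring $\Z[\Lambda_0]^W$ is spanned by the characters of modules $X^{\Fr}$ with weights in $\Lambda_0$. The double braiding of such a module with any other is $q^{2(\mu,\nu)}=1$. So the crossing changes in (2) hold in $\sk^{\mathrm{all}}(M)$, and we apply $\chi$.

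For (3), let $X,Y$ be complexes in $\cT_k$ and let $f:YX\to XY$ be a chain map. The coefficient of $e_{\nu,\mu}$ in $\hc(\chi[X,Y,f])$ is the supertrace of the block $f_{\nu,\mu}$ composed with the flip. This can be computed on cohomology. So $\hc\circ\chi$ is given on all modules by the formula that defines $\hc$. That formula only involves the weight spaces, which are the same for $X$ and $X^{\Fr}$. Now apply Theorem \ref{thm:main} to $G$ and $G^*$.
\end{proof}

\begin{remark}
If $G$ is simple and simply laced, all the $l_i$ equal a single number $l$, and $\Lambda^*=l\Lambda$. The inclusion in (1) is then the Adams operation $z^\nu\mapsto z^{l\nu}$. For $SL_2$ it gives the Chebyshev polynomials of \cite{BW16}, and for $SL_n$ it gives the power elementary polynomials of \cite{BH24}.
\end{remark}

\subsection{The center}
Here we do not need \eqref{eq:lusztig}. By \eqref{eq:torus}, the center $Z$ of $\TT_k$ is spanned by the $e_{\nu,\mu}$ with $\nu,\mu\in\Lambda_0$. It is a Laurent polynomial ring, and $\TT_k$ is an Azumaya algebra over it of rank $N^2$, where $N=[\Lambda:\Lambda_0]$.

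\begin{theorem}\label{thm:center}
Let $k$ be algebraically closed and let $q$ be any root of unity. Then $\cS_k$ has center $Z^W$ and is a finite module over it. Each free $W$-orbit of closed points of $\operatorname{Spec}Z$ is the central character of a unique irreducible representation of $\cS_k$, and this representation has dimension $N$.
\end{theorem}
\begin{proof}
We have $\cS_k=\TT_k^W$ by Theorem \ref{thm:main}. The ring $Z^W$ is Noetherian and $\TT_k$ is finite over it, so the submodule $\TT_k^W$ is finite too. Since $\Lambda_0$ has finite index, $W$ acts faithfully on $Z$. So it acts freely on a dense open set $U\subset\operatorname{Spec}Z$. By Galois descent, the pullback of $\TT_k^W$ along $U\to U/W$ is $\TT_k|_U$. Hence $\TT_k^W$ is Azumaya of rank $N^2$ over $U/W$, which gives the statement about representations. It also shows that a central element of $\TT_k^W$ lies in $\TT_k\cap\Frac(Z^W)=Z^W$.
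\end{proof}

\section{Appendix}
We finish by writing out Theorem \ref{thm:main} in rank one and for the symplectic groups.

\subsection{Frohman and Gelca}
Let $G=SL_2$, so that $\Lambda=\Z$, and take $(1,1)=1$. With a suitable sign in the twist, $\cT$ is the additive idempotent completion of the Temperley--Lieb category, and $\cS$ is the Kauffman bracket skein algebra $K$ of the torus. For $\xx\in\Z^2$ put $t_\xx=e_\xx+e_{-\xx}$. Theorem \ref{thm:main} says that $K$ has a basis consisting of $1$ and the $t_\xx=t_{-\xx}$ with $\xx\neq0$, and that
\begin{equation}\label{eq:fg}
t_\xx t_\yy=q^dt_{\xx+\yy}+q^{-d}t_{\xx-\yy},\qquad d=\det[\xx\ \yy].
\end{equation}
This is the formula of \cite{FG00}.

\subsection{Morton, Pokorny and Samuelson}
Let $G=Sp_{2n}$, with the standard form on $\Lambda=\Z^n$. Then $\TT$ is the $n$th tensor power of the quantum torus of rank one, and $W=(\Z/2)^n\rtimes S_n$. Taking invariants in two steps gives the following.

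\begin{corollary}
Over $\Z[q^{\pm1}]$, the $Sp_{2n}$ skein algebra of the torus is the algebra $(K^{\otimes n})^{S_n}$ of symmetric tensors in the Kauffman bracket skein algebra.
\end{corollary}

Let $D_\xx$ be the sum of the $n$ copies of $t_\xx$ in $K^{\otimes n}$. By \eqref{eq:fg},
\[
[D_\xx,D_\yy]=(q^d-q^{-d})(D_{\xx+\yy}-D_{\xx-\yy}),\qquad D_\xx=D_{-\xx}.
\]
These are the defining relations of the Kauffman skein algebra of the torus in \cite{MPS19}. In characteristic zero, the symmetric tensors in any algebra are generated by the sums of the $n$ copies of its elements. So over $\Q(q)$, the algebra with this presentation maps onto the $Sp_{2n}$ skein algebra for every $n$. This accounts for the Lie algebra found in \cite{MPS19}: up to its center, it is $K$ with the commutator bracket.

\end{document}
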